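\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\fkO}{\mathfrak O}
\newcommand{\fkm}{\mathfrak m}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}
\newcommand{\Sc}{\mathrm{sc}}
\newcommand{\sms}{\mathrm{ss}}
\newcommand{\FS}{\mathrm{FS}}
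\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The local Langlands conjecture over close local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a local field of characteristic $p>0$. We prove that the local Langlands conjecture for quasi-split groups over $F$ follows from the same conjecture over $p$-adic fields. Any infinite family of $p$-adic fields with the same residue field as $F$ suffices. The conjecture is taken in its refined form, with the internal structure of packets, the endoscopic character identities, generic members, the formal degree formula and compatibility with Fargues--Scholze. The prime $p$ is arbitrary, the groups may be wildly ramified, and no form of depth preservation is assumed.
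\end{abstract}

\maketitle

\section{Introduction}

Let $F=\BF_q((t))$ be a local field of characteristic $p$ and let $G$ be a quasi-split connected reductive group over $F$. We begin with the method of close local fields. A $p$-adic field $F'$ with residue field $\BF_q$ and ramification index at least $m$ has the same ring of integers as $F$ modulo the $m$-th power of the maximal ideal. Deligne \cite{Del84} deduced that the Weil groups of $F$ and $F'$ agree modulo their $m$-th ramification subgroups. For large $m$ this attaches to $G$ a group $G'$ over $F'$, and gives a bijection
\[
\{\text{$m$-ramified parameters for $G$}\}\longleftrightarrow\{\text{$m$-ramified parameters for $G'$}\}.
\]
Kazhdan \cite{Kaz86} for split groups, and Ganapathy \cite{Gan22} in general, compared the Hecke algebras of congruence subgroups $K_n$ and $K_n'$. When $m$ is large compared with $n$, they obtain a bijection
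\[
\{\text{irreducible $\pi$ with $\pi^{K_n}\neq0$}\}\longleftrightarrow\{\text{irreducible $\pi'$ with $\pi'^{K'_n}\neq0$}\}.
\]

A principal aim of this theory is to carry the local Langlands correspondence from characteristic $0$ to characteristic $p$. This has been done for particular families: $\mathrm{GSp}_4$ with $p>2$ \cite{Gan15}, inner forms of $\SL_n$ \cite{ABPS16}, and split classical groups with $p$ large \cite{GV17}. The wish to treat general groups motivated the study of Tits groups of Iwahori--Weyl groups in \cite{GH23,Gan24}; see also \cite{Var26}. For general groups, Mishra \cite{Mis25} transfers Bernstein blocks, and with them a parametrization, when $p$ is large. Anantha Krishna \cite{AK26} transfers the formal degree formula, assuming that the correspondence exists over both fields and respects the two bijections. Li-Huerta \cite{LH24} proves that Fargues--Scholze parameters respect them modulo $\ell$, and on wild inertia in characteristic $0$.

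In this article we carry out the transfer for all quasi-split groups and all $p$. By the local Langlands conjecture we mean Conjecture \ref{conj}. It asks for a partition of the tempered dual into packets, indexed by tempered parameters and parametrized by representations of component groups. The packets must be compatible with Fargues--Scholze, satisfy the formal degree formula of Hiraga--Ichino--Ikeda, have a unique generic member, and satisfy stability and the endoscopic character identities.

\begin{theorem}\label{thm:main}
Suppose that the local Langlands conjecture holds for quasi-split groups over infinitely many non-isomorphic $p$-adic fields with residue field $\BF_q$. Then it holds for all quasi-split groups over $\BF_q((t))$.
\end{theorem}

So the conjecture in characteristic $0$ implies the conjecture in characteristic $p$. Theorem \ref{thm:precise} gives a version for one group at a time.

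The proof rests on the following unconditional results. Let $F_i$ be a sequence of distinct $p$-adic fields with residue field $\BF_q$. Write $G_i$ and $\pi_i$ for the transfers of $G$ and $\pi$ to $F_i$. The words ``almost all'' refer to an arbitrary non-principal ultrafilter.

\begin{theorem}\label{thm:intro}
\begin{enumerate}
\item Let $\pi$ be an irreducible representation of $G(F)$, and let $\gamma_i\in G_i(F_i)$ converge to a regular semisimple $\gamma\in G(F)$. For almost all $i$ we have $\Theta_{\pi_i}(\gamma_i)=\Theta_\pi(\gamma)$, and $\pi_i$ is generic if and only if $\pi$ is.
\item The Whittaker normalized transfer factors for $G_i$ converge to those for $G$, in the sense of Proposition \ref{prop:factors}.
\item Let $\sigma^{(i)}$ be unitary supercuspidal representations of $G_i(F_i)$ with bounded formal degrees. There is an $n$ such that, for almost all $i$, a twist of $\sigma^{(i)}$ by a character has a non-zero vector fixed by the $n$-th congruence subgroup.
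\end{enumerate}
\end{theorem}

Part (1) extends results of Lemaire \cite{Lem01} and Badulescu \cite{Bad02} for $\GL_n$ and of \cite{Gan15,GV17} for split groups.

Here is an outline of the argument. The bounded sequences in the ultraproduct of the $F_i$ form a henselian valuation ring $R$ with residue field $F$. This is a variant of the family of local fields introduced by Li-Huerta \cite{LH24}; such families are also used in \cite{BI26}. Points, tori and embeddings lift from $F$ to $R$ by Hensel's lemma. This replaces the choice of representatives of the Iwahori--Weyl group, and only the Tits group of the finite Weyl group is needed. Parts (1) and (2) are proved in this way in \S\ref{sec:reps} and \S\ref{sec:factors}.

The main difficulty is that the packets over $F_i$ attached to a fixed parameter might have depth tending to infinity, and so disappear in the limit. Depth preservation cannot be invoked, since it already fails for wildly ramified tori \cite{MP19}. We exclude this by a divisibility argument. A formal degree is an alternating sum of dimensions of representations of a pro-$p$ group, with bounded denominators. These dimensions are divisible by a high power of $p$ unless the depth is small up to twist. This proves (3), and the formal degree formula then bounds the depth. Compatibility with Fargues--Scholze is obtained in \S\ref{sec:main} by using Li-Huerta's theorem for all $\ell$ together with Scholze's independence of $\ell$ \cite{Sch25}.

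\section{Preliminaries}

\subsection{Notation}
For a non-archimedean local field $k$, let $\fkO_k$ be its ring of integers, $W_k$ its Weil group and $I_k^m$ the ramification subgroups in the upper numbering. Representations are smooth and complex unless stated otherwise. The character $\Theta_\pi$ is viewed as a function on the regular semisimple set. A parameter or cocycle is \emph{$m$-ramified} if $I_k^m$ acts trivially on the dual group and the cocycle is trivial on $I_k^m$. Every parameter is $m$-ramified for some $m$.

\subsection{Close local fields}
Fix pairwise non-isomorphic $p$-adic fields $F_i$, $i\in\mathbb N$, with residue field $\BF_q$ and uniformizers $\varpi_i$. Their ramification indices $e_i$ tend to infinity, because $\BQ_p$ has finitely many extensions of each degree. We identify $\fkO_{F_i}/\varpi_i^{e_i}$ with $\fkO_F/t^{e_i}$ by $\varpi_i\mapsto t$.

Fix a non-principal ultrafilter on $\mathbb N$, to which ``almost all'' will refer. Write ${}^*X$ for the ultraproduct of sets $X_i$, and $x_i$ for the components of $x\in{}^*X$. We use two facts without comment. A sequence with finitely many values is constant for almost all $i$. If, for every $x\in{}^*X$, a property holds for $x_i$ for almost all $i$, then for almost all $i$ it holds on all of $X_i$.

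Let $R$ be the ring of $x\in\prod F_i$, modulo the ultrafilter, whose valuations are bounded below. It is a valuation ring of the ultraproduct ${}^*F$ of the $F_i$. It is henselian, being a coarsening of a henselian valuation. Its maximal ideal $\fkm$ consists of the $x$ whose valuations tend to infinity, and $R/\fkm=F$. We write $\bar x$ for the reduction of $x$.

Fix a character $\psi$ of $F$ of level zero, that is, trivial on $\fkO_F$ and non-trivial on $t^{-1}\fkO_F$. Let $\psi_i$ be a character of $F_i$ of level zero which agrees with $\psi$ on $\varpi_i^{-e_i}\fkO_{F_i}/\fkO_{F_i}$. For $x\in R$ we have $\psi_i(x_i)=\psi(\bar x)$ for almost all $i$.

By \cite[\S\S 3.4--3.7]{Del84} there are isomorphisms $W_F/I_F^{e_i}\cong W_{F_i}/I_{F_i}^{e_i}$, which we fix. They preserve the ramification filtrations, and the local constants formed with $\psi$ and $\psi_i$. A finite Galois extension $E/F$ corresponds to extensions $E_i/F_i$ with the same group, and the fields $E_i$ become arbitrarily close to $E$, equivariantly. The ring $R_E$ built from the $E_i$ is therefore the finite \'etale $R$-algebra with residue field $E$. Deligne's compatibility with class field theory takes the following form.
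\begin{equation}\label{eq:cft}
\parbox{0.85\textwidth}{If $w\in W_E$ corresponds to $w_i\in W_{E_i}$, then the images of the $w_i$ in $E_i^\times$ define an element of $R_E^\times$ whose reduction is the image of $w$ in $E^\times$.}
\end{equation}

A finitely presented $R$-scheme $\bX$ has a special fibre $X$ over $F$, and it defines schemes $X_i$ over $F_i$ for almost all $i$. We have $\bX(R)\subset\bX({}^*F)$ if $\bX$ is separated, and $\bX({}^*F)$ is the ultraproduct of the $X_i(F_i)$. If $\bX$ is smooth, then $\bX(R)\to X(F)$ is surjective. For a group scheme, $\bX(\fkm)$ denotes the kernel of this map. We say that subsets $C_i\subset X_i(F_i)$ \emph{converge} to $C\subset X(F)$ if
\[
{}^*C=\{x\in\bX(R)\mid\bar x\in C\}.
\]
Volumes are formed with the measures that give the rings of integers volume $1$.

\begin{lemma}\label{lem:vol}
Let $\bX$ be a smooth affine $R$-scheme with a nowhere vanishing form $\eta$ of top degree. If $C_i$ converges to a compact open set $C$, then $\int_{C_i}|\eta_i|=\int_C|\bar\eta|$ for almost all $i$.
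\end{lemma}

\begin{proof}
A compact open subset of $X(F)$ is cut out by finitely many congruences on coordinates, so it is the limit of the sets cut out by the same congruences. We may therefore partition $C$. This reduces us to the case where there are \'etale coordinates $z$ on an open subscheme, such that $\bar z$ maps $C$ bijectively onto a polydisc $D$ and $|\bar\eta/d\bar z|$ is constant on $C$. By Hensel's lemma, $z$ maps ${}^*C$ bijectively onto the set of points of $R^{\dim X}$ that reduce into $D$. So for almost all $i$, the map $z_i$ takes $C_i$ bijectively onto a polydisc of the same size, and $|\eta_i/dz_i|$ has the same constant value on $C_i$.
\end{proof}

\subsection{Quasi-split groups}\label{sec:qs}
Quasi-split groups will always be pinned. So $G$ is the twist of a pinned split group $\mathsf G$ over $\BZ$ by an action of $\Gamma=\Gal(E/F)$ through pinned automorphisms. We enlarge $E$ when convenient. The same twist defines $\bG$ over $R$ and $G_i$ over $F_i$. All these groups have the same dual group $\hat G$. A parameter $\varphi$ for $G$ defines parameters $\varphi_i$ for $G_i$, and for $e_i\geq m$ this is a bijection on $m$-ramified parameters.

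The Borel subgroups $B=TU$ and $B^-=TU^-$, the standard Levi subgroups, the maximal split central torus $A$ and the simply connected cover $G_\Sc$ of the derived group are all defined over $R$. The pinning and $\psi$ define a generic character $\psi_U$ of $U(F)$, and likewise over $F_i$. ``Generic'' refers to these characters. Every Whittaker datum arises in this way from some pinning.

Put $K_0=G(F)\cap\mathsf G(\fkO_E)$. For $n\geq1$, let $K_n$ be the normal pro-$p$ subgroup of elements of $K_0$ that are trivial in $\mathsf G(\fkO_E/t^n)$. The analogous groups $K_{n,i}$ converge to $K_n$. For $n\geq 1$, the group $K_n$ inherits from $\mathsf G(E)$ an Iwahori factorization for every parabolic subgroup containing $T$.

The group $K_0$ is the stabilizer of the point $x_0$ of the enlarged building of $G(F)$ given by a Chevalley--Steinberg system \cite[\S 4.2]{BT84}. It contains the Tits representatives of the relative Weyl group. Hence \cite[\S 3.3]{Tit79}
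\[
G(F)=B(F)K_0=K_0T^+K_0,\qquad T^+=\{a\in T(F)\mid |\alpha(a)|\leq1\text{ for all }\alpha>0\}.
\]
The valuation of $E$ identifies $\Lambda=T(F)/(T(F)\cap K_0)$ with a subgroup of $X_*(T)^\Gamma$ containing $[E:F]X_*(T)^\Gamma$. The image $\Lambda^+$ of $T^+$ is a finitely generated monoid. It parametrizes the $K_0$-double cosets, and we write $\lambda(g)\in\Lambda^+$ for the invariant of $g$. Since $\bT(R)\to T(F)$ is surjective, $G_i$ has the same $\Lambda$ for almost all $i$. An element $g\in\bG({}^*F)$ lies in $\bG(R)$ exactly when $\lambda(g_i)$ is constant for almost all $i$.

We use the Haar measure $|c|^{-1}|c\,\omega|$ on $G(F)$, as in \cite{HII08}. Here $\omega$ generates the invariant forms of top degree on $\mathsf G$, and $c\in E^\times$ makes $c\,\omega$ rational over $F$. By Hilbert's Theorem 90 we can choose $c$ over $R_E$. So Lemma \ref{lem:vol} gives $\vol(K_{n,i})=\vol(K_n)$ for almost all $i$. Formal degrees $d(\pi)$ are taken for the quotient measure on $G(F)/A(F)$.

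\begin{lemma}\label{lem:over}
Let $Y_i\subset G_i(F_i)$ be subsets with $\bG(\fkm)\subset{}^*Y$. Then there is an $n$ such that $K_{n,i}\subset Y_i$ for almost all $i$.
\end{lemma}

\begin{proof}
Suppose not. Let $n(i)$ be the largest $n\leq i$ with $K_{n,i}\not\subset Y_i$. Then $n(i)$ tends to infinity along the ultrafilter. Elements $g_i\in K_{n(i),i}\smallsetminus Y_i$ define a point of $\bG(\fkm)$ outside ${}^*Y$.
\end{proof}

\section{Statement of the local Langlands conjecture}

In this section $G$ is quasi-split over any non-archimedean local field $k$, and $\psi$ has level zero.

\subsection{Semisimple parameters}\label{sec:FS}
Fargues and Scholze \cite{FS21} attach a semisimple parameter to each irreducible representation over $\bar\BQ_\ell$ or $\bar\BF_\ell$, for $\ell\neq p$. By \cite[Theorem 1.1]{Sch25}, each irreducible complex representation $\pi$ has a semisimple parameter $\FS(\pi)$ that gives the $\ell$-adic one under every isomorphism $\iota:\BC\cong\bar\BQ_\ell$. The map $\FS$ is compatible with twisting by characters, with central characters and with normalized parabolic induction \cite[Theorem I.9.6]{FS21}.

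Let $f$ be a regular function on $(\hat G\rtimes\Gamma)^r$, defined over $\BZ$ and invariant under conjugation by $\hat G$. Let $w_1,\dots,w_r\in W_k$. We call $f(\varphi(w_1),\dots,\varphi(w_r))$ an \emph{excursion value} of $\varphi$. A semisimple complex parameter is determined by its excursion values \cite[Proposition 11.7]{Laf18}. Excursion operators are defined over $\BZ_\ell[\sqrt q]$ \cite[\S IX.5]{FS21}. So if $\iota\pi$ has a stable lattice, then the excursion values of $\iota\FS(\pi)$ are integral, and they reduce to those of any irreducible subquotient of the reduced lattice.

\subsection{The conjecture}
For a tempered parameter $\varphi:W_k\times\SL_2(\BC)\to{}^LG$, let $S_\varphi$ be its centralizer in $\hat G$. Put
\[
\CS_\varphi=\pi_0\bigl(S_\varphi/Z(\hat G)^\Gamma\bigr),\qquad
\CS_\varphi^\natural=\pi_0(S_\varphi\cap\hat G^\natural),\qquad \hat G^\natural=\ker(\hat G\to\hat A).
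\]
Let $\Ad$ be the adjoint representation on the Lie algebra $\hat{\mathfrak g}^\natural$ of $\hat G^\natural$. Put $\varphi^\sms(w)=\varphi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$.

\begin{definition}
A \emph{parametrization} for $G$ is a partition of the irreducible tempered representations of $G(k)$ into sets $\Pi_\varphi$, indexed by the classes of tempered parameters, together with bijections $\Pi_\varphi\to\Irr(\CS_\varphi)$, $\pi\mapsto\rho_\pi$. We put $S\Theta_\varphi=\sum_{\pi\in\Pi_\varphi}\dim\rho_\pi\cdot\Theta_\pi$.
\end{definition}

A semisimple $s\in S_\varphi$ defines an endoscopic group $H$ with $\hat H=Z_{\hat G}(s)^\circ$. Choose a $z$-extension $H_1\to H$ and an $L$-embedding $\xi_1:\hat H\cdot\varphi(W_k)\to{}^LH_1$ such that $\varphi^1=\xi_1\circ\varphi$ is tempered. Let $\Delta$ be the Whittaker normalized transfer factor \cite{LS87}, \cite[\S 5.5]{KS12}, without the term $\Delta_{IV}$. For its definition in characteristic $p$ see \cite{Dil23}. Our arguments treat its terms one at a time, so they apply to each of the sign conventions in \cite{KS12}. Put $D_G(\delta)=\prod_\alpha|\alpha(\delta)-1|^{1/2}$.

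\begin{conjecture}[see \cite{Kal16,HII08,FS21}]\label{conj}
The quasi-split groups over $k$ have parametrizations with the following properties, for every tempered $\varphi$ and $\pi\in\Pi_\varphi$.
\begin{enumerate}
\item[(L1)] $\FS(\pi)=\varphi^\sms$.
\item[(L2)] $\pi$ is square-integrable modulo the centre if and only if $\varphi$ is discrete, and then
\[
d(\pi)=\frac{\dim\rho_\pi}{|\CS_\varphi^\natural|}\,|\gamma(0,\Ad\circ\varphi,\psi)|.
\]
\item[(L3)] $\pi$ is generic if and only if $\rho_\pi$ is trivial.
\item[(L4)] $S\Theta_\varphi$ is constant on strongly regular stable classes. For $(s,H_1,\xi_1)$ as above and strongly regular $\delta\in G(k)$,
\[
D_G(\delta)\sum_{\pi\in\Pi_\varphi}\tr\rho_\pi(s)\,\Theta_\pi(\delta)=\sum_\gamma\Delta(\gamma^1,\delta)\,D_H(\gamma)\,S\Theta_{\varphi^1}(\gamma^1).
\]
Here $\gamma$ runs over the stable classes in $H(k)$ related to $\delta$, and $\gamma^1\in H_1(k)$ lifts $\gamma$.
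\end{enumerate}
\end{conjecture}

In characteristic $0$, Weyl's integration formula shows that (L4) is equivalent to the usual identity for matching test functions. A parametrization extends to all irreducible representations by the Langlands classification \cite{SZ18}.

\section{Representations over close local fields}\label{sec:reps}

Nothing in this section or the next assumes Conjecture \ref{conj}.

\subsection{A Hecke algebra isomorphism}
Fix $n\geq1$. Let $\CH_n$ be the convolution algebra of compactly supported $K_n$-bi-invariant measures on $G(F)$, and define $\CH_{n,i}$ likewise. Let $[g]$ be the bi-invariant probability measure on $K_ngK_n$. These measures form a basis of $\CH_n$. The next statement is a form of the theorem of Kazhdan and Ganapathy. We include a proof, whose first half is Kazhdan's argument, because we need this precise form.

\begin{proposition}\label{prop:hecke}
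For almost all $i$ there is an algebra isomorphism $\kappa_i:\CH_n\to\CH_{n,i}$ that induces a bijection of bases. This bijection preserves $\lambda(g)$, the index $|K_ngK_n/K_n|$, and inversion. For each $g\in\bG(R)$ we have $\kappa_i[\bar g]=[g_i]$ for almost all $i$, and this property determines $\kappa_i$ for almost all $i$.
\end{proposition}

\begin{proof}
For $g,h\in\bG(R)$, we have $[\bar g]=[\bar h]$ if and only if $[g_i]=[h_i]$ for almost all $i$. Choose $n'\geq n$ with $\bar h^{-1}K_{n'}\bar h\subset K_n$, and let $x$ run over representatives of the finite group ${}^*K_n/{}^*K_{n'}=K_n/K_{n'}$. Then $[\bar g][\bar h]$ is the average of the $[\bar g\bar x\bar h]$. For almost all $i$, $[g_i][h_i]$ is the average of the $[g_ix_ih_i]$. So any one polynomial relation among elements $[\bar g]$ holds among the $[g_i]$ for almost all $i$.

Choose $a_1,\dots,a_r\in\bT(R)$ whose images generate $\Lambda^+$, and representatives of ${}^*K_0/{}^*K_n=K_0/K_n$. By the Cartan decomposition and the Iwahori factorization, every basis element has the form
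\[
[\bar x\,\bar a_1^{m_1}\cdots\bar a_r^{m_r}\,\bar y]=[\bar x]\,[\bar a_1]^{m_1}\cdots[\bar a_r]^{m_r}\,[\bar y],
\]
with $x,y$ among the representatives and $m_j\geq 0$. The same holds over $F_i$ for almost all $i$. The algebra $\CH_n$ is finite over a finitely generated centre \cite{Ber84}, so it is finitely presented. Hence for almost all $i$ there is a homomorphism $\kappa_i$ that sends each of these generators $[\bar g]$ to $[g_i]$. It maps the basis onto the basis and preserves $\lambda$. It is bijective on basis elements with $\lambda=0$.

It follows that $\kappa_i$ preserves the linear form $\tau$ giving the coefficient of $[1]$. Now $\tau([g][h])$ equals $|K_ngK_n/K_n|^{-1}$ if $[h]=[g^{-1}]$, and is $0$ otherwise. So $\tau$ vanishes on no non-zero ideal, and $\kappa_i$ is injective. The same formula shows that $\kappa_i$ preserves indices and inversion. The formula for $\kappa_i[\bar g]$ follows by writing $\bar g$ as above. Uniqueness follows from finite generation.
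\end{proof}

Let $\Irr_n(G)$ be the set of irreducible representations of $G(F)$ with non-zero $K_n$-fixed vectors. We obtain bijections $\Irr_n(G)\to\Irr_n(G_i)$, $\pi\mapsto\pi_i$, with $\pi^{K_n}=\pi_i^{K_{n,i}}$. By uniqueness, the isomorphisms for two values of $n$ are compatible for almost all $i$. So each vector $v$ of $\pi$ defines vectors $v_i$ of $\pi_i$, and for $g\in\bG(R)$
\begin{equation}\label{eq:action}
(\pi(\bar g)v)_i=\pi_i(g_i)v_i\quad\text{for almost all }i.
\end{equation}

Let $M$ be a standard Levi subgroup. If $\pi$ has supercuspidal support $(M,\sigma)$, then
\begin{equation}\label{eq:level}
\pi\in\Irr_n(G)\iff\sigma\in\Irr_n(M).
\end{equation}
One implication follows from the Iwasawa decomposition and the other from Jacquet's lemma.

\begin{proposition}\label{prop:basic}
For almost all $i$, the following hold for all $\pi\in\Irr_n(G)$.
\begin{enumerate}
\item $\pi_i$ is supercuspidal, square-integrable modulo the centre, or tempered, exactly when $\pi$ is. In the square-integrable case $d(\pi_i)=d(\pi)$.
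\item The transfer commutes with twisting by unramified characters.
\item $\pi$ has supercuspidal support $(M,\sigma)$ if and only if $\pi_i$ has supercuspidal support $(M_i,\sigma_i)$, for $\sigma\in\Irr_n(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_t=\{\nu(t)\mid\nu\in X_*(A)\}$, a cocompact subgroup of the centre. For almost all $i$, $\kappa_i[\nu(t)]=[\nu(\varpi_i)]$ for all $\nu$. The bi-invariant matrix coefficients of $\pi$ and $\pi_i$ take equal values on corresponding double cosets, and these cosets have equal volumes. The three properties in (1) say that these coefficients, taken modulo $A_t$, have compact support, lie in $L^2$, or lie in every $L^{2+\varepsilon}$; in the last two cases $A_t$ is to act unitarily. This proves (1), the formal degree being given by Schur's relations. Part (2) holds because the value of an unramified character at $g$ depends only on $\lambda(g)$.

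Let $P=MN$ be a parabolic subgroup with Levi factor $M$. Let $z=\nu(t)$ be central in $M$ and strictly contract $N$. Call $m\in M(F)$ positive if $m$ contracts $K_n\cap N$ and $m^{-1}$ contracts $K_n\cap N^-$. The map $\pi^{K_n}\to(\pi_N)^{K_n\cap M}$ to the Jacquet module is surjective, and its kernel is the generalized null space of $[z]$. For positive $m$ it intertwines the operators $[m]$ for $G$ and for $M$ \cite[\S 4.1]{Cas}. The Hecke algebra of $M$ is generated by $[z]^{-1}$ and finitely many $[m]$ with $m$ positive. Lifts of these $m$ are positive for almost all $i$. So, for almost all $i$, the isomorphism for $M$ identifies $(\pi_N)^{K_n\cap M}$ with the corresponding module for $\pi_i$, for all $\pi$ at once. By (2) the same holds for normalized Jacquet modules. Together with (1), this gives (3).
\end{proof}

\subsection{On characters}
We make Harish-Chandra's proof of local constancy \cite{HC81} uniform in $i$.

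\begin{proposition}\label{prop:char}
Let $\pi\in\Irr_n(G)$, and let $\gamma\in\bG(R)$ have regular semisimple reduction. Then $\Theta_{\pi_i}(\gamma_i)=\Theta_\pi(\bar\gamma)$ for almost all $i$.
\end{proposition}

\begin{proof}
For regular semisimple $g$, the map
\[
f_g:G\times B^-\to G,\qquad (x,b)\mapsto xgx^{-1}b,
\]
is smooth in every characteristic \cite[Theorem 1]{HC81}. Put $J=K_n\cap B^-$. Let $\mu_g$ be the image under $f_g$ of the Haar probability measure on $K_0\times J$. Its density $h(g,y)$ is the volume of $f_g^{-1}(y)\cap(K_0\times J)$ for the relative volume form, divided by $\vol(K_0\times J)$. It is locally constant in $(g,y)$, and compactly supported when $g$ stays in a compact set. Choose $N\geq n$ such that every $g\in K_N\bar\gamma$ is regular semisimple and has $\mu_g$ left $K_N$-invariant.

Let $g\in{}^*K_N\gamma$. Then $f_g$ is smooth over $R$. For $y\in\bG(R)$, Lemma \ref{lem:vol} applied to $f_g^{-1}(y)$ gives $h_i(g_i,y_i)=h(\bar g,\bar y)$ for almost all $i$. For $y\in\bG({}^*F)$ outside $\bG(R)$ we have $h_i(g_i,y_i)=0$. Hence, for almost all $i$, the measure $\mu_g$ is left $K_{N,i}$-invariant for every $g\in K_{N,i}\gamma_i$.

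We now argue over $F$; the same argument applies over such an $F_i$. For $g\in K_N\bar\gamma$, put
\[
Q(g)=\int_{K_0}\pi(xgx^{-1})\,dx,
\]
using the Haar probability measure. If $v$ is fixed by $J$, then $Q(g)v=\pi(\mu_g)v$ is fixed by $K_N$. The vectors in $\pi(a)\pi^{K_n}$ with $a\in T^+$ are fixed by $J$, and their $K_0$-translates span $\pi$. Since $Q(g)$ commutes with $K_0$, which normalizes $K_N$, we get $Q(g)=eQ(g)$, where $e$ is the projector onto $\pi^{K_N}$. Thus
\[
Q(g)=\int_{K_0}\pi(x)\,e\,\pi(\bar\gamma)\,\pi(x)^{-1}\,dx
\]
is independent of $g$. For $\phi\in C_c^\infty(K_N\bar\gamma)$ it follows that
\[
\tr\pi(\phi)=\tr\int\phi(g)Q(g)\,dg=\tr\bigl(e\pi(\bar\gamma)e\bigr)\int\phi.
\]
So $\Theta_\pi(\bar\gamma)$ is the trace of $[\bar\gamma]\in\CH_N$ on $\pi^{K_N}$. Likewise $\Theta_{\pi_i}(\gamma_i)$ is the trace of $[\gamma_i]\in\CH_{N,i}$. Proposition \ref{prop:hecke} finishes the proof.
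\end{proof}

\subsection{On generic representations}

\begin{proposition}\label{prop:generic}
A representation $\pi\in\Irr_n(G)$ is generic if and only if $\pi_i$ is generic for almost all $i$.
\end{proposition}

\begin{proof}
Suppose that $\pi_i$ has a non-zero Whittaker functional $l_i$ for almost all $i$. By the Iwasawa decomposition, $l_i(w_i)\neq0$ for some $w_i\in\pi_i(a_i)\pi_i^{K_{n,i}}$ with $a_i\in T_i(F_i)$. Then $\psi_U$ is trivial on $a_i(K_{n,i}\cap U_i)a_i^{-1}$.

We claim that $|\alpha(a_i)|$ is bounded above for each absolute simple root $\alpha$. Suppose not. Let $R_\alpha$ be the \'etale extension of $R$ over which $\alpha$ is defined, and choose $x\in R_\alpha$ such that $\psi$ is non-trivial on the trace of $\bar x$. Then $\alpha(a)^{-1}x$ has reduction zero. The projection of $\bU$ to its simple root coordinates is smooth. So $\alpha(a)^{-1}x$ is the $\alpha$-coordinate of some $u\in\bU(\fkm)$ whose simple coordinates outside the orbit of $\alpha$ vanish. Then $u_i\in K_{n,i}$ and $\psi_U(a_iu_ia_i^{-1})\neq1$, a contradiction.

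By the claim there is an $N$, independent of $i$, such that $w_i$ is fixed by $K_{N,i}\cap B_i^-$. Averaging $w_i$ over $K_{N,i}\cap U_i$ gives a $K_{N,i}$-fixed vector on which $l_i$ is non-zero. If $\pi$ were not generic, each vector in a basis of $\pi^{K_N}$ would be a finite sum of vectors $\pi(u)v-\psi_U(u)v$. By \eqref{eq:action} these relations would persist for almost all $i$, so $l_i$ would vanish on $\pi_i^{K_{N,i}}$. Hence $\pi$ is generic.

Conversely, let $\pi$ be generic, and suppose first that it is supercuspidal. The matrix coefficients embed $\pi$ as a direct summand of a space of functions on $G(F)$ with compact support modulo the centre. So some coefficient $c$ satisfies $\int_{U(F)}c(u)\psi_U(u)^{-1}du\neq0$. Increase $n$ so that $c$ is $K_n$-bi-invariant. The corresponding coefficients $c_i$ of $\pi_i$ are supported on a fixed finite set of invariants $\lambda$ modulo the centre. So the supports of $c_i|_{U_i(F_i)}$ converge to the support of $c|_{U(F)}$. The integrals for $c_i$ and $c$ are then the same finite sum over cosets of $K_n\cap U$. Thus $\pi_i$ is generic for almost all $i$.

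In general, let $(M,\sigma)$ be the supercuspidal support of $\pi$. The finite set of irreducible representations with this support has exactly one generic member if $\sigma$ is generic, and none otherwise \cite[\S 1]{CS80}. So $\sigma$ is generic, and hence so is $\sigma_i$. By \eqref{eq:level} and Proposition \ref{prop:basic}(3), the generic representation with support $(M_i,\sigma_i)$ is the transfer of one with support $(M,\sigma)$. The latter is the same $\pi'$ for almost all $i$. By the first part $\pi'$ is generic, so $\pi'=\pi$.
\end{proof}

\subsection{On formal degrees}

\begin{lemma}\label{lem:comm}
Suppose that $G$ is semisimple and simply connected. For each $n\geq1$ there is an $n'$ such that $K_{n',i}\subset[K_{n,i},K_{n,i}]$ for almost all $i$.
\end{lemma}

\begin{proof}
Choose $a\in\bT(R)\cap{}^*K_n$ with regular reduction. The map $u\mapsto aua^{-1}u^{-1}$ from $\bU$ to itself is \'etale at $1$. So every element of $\bU(\fkm)$ is a commutator of two elements of ${}^*K_n$.

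The group $K_n$ is Zariski dense in $G$. So the span of the spaces $\Ad(x)\mathrm{Lie}(U)$, $x\in K_n$, is a $G$-submodule of $\mathrm{Lie}(G)$, and in particular an ideal. Over $E$ it contains all root vectors $X_\alpha$, hence all $[X_\alpha,X_{-\alpha}]$. These span $\mathrm{Lie}(T)$, because $G$ is simply connected. So there are $x_1,\dots,x_r\in{}^*K_n$ such that
\[
\bU^r\to\bG,\qquad(u_j)\mapsto\prod_jx_ju_jx_j^{-1},
\]
is smooth at $1$. Every element of $\bG(\fkm)$ is therefore a product of $r$ commutators of elements of ${}^*K_n$. Now apply Lemma \ref{lem:over}.
\end{proof}

A class in $H^1(W_{F_i},Z(\hat G))$ defines a character of $G_i(F_i)$ that is trivial on $U_i(F_i)$ and $U_i^-(F_i)$. Below, ``character'' means one of these.

\begin{proposition}\label{prop:degree}
Let $\sigma^{(i)}$ be irreducible unitary supercuspidal representations of $G_i(F_i)$ with bounded formal degrees. There are an integer $n'$ and characters $\chi^{(i)}$ such that $\sigma^{(i)}\otimes\chi^{(i)}\in\Irr_{n'}(G_i)$ for almost all $i$.
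\end{proposition}

\begin{proof}
We work over $F_i$ and drop the index $i$, writing $k=F_i$. All constants are independent of $i$.

(a) \emph{There is a constant $D$ such that $\sigma$ contains an irreducible representation of $K_1$ of dimension at most $D$.}

Choose an alcove of the reduced building whose closure contains the image of $x_0$. Let $\theta$ run over faces of this alcove that represent the $G(k)$-orbits of facets, and let $G_\theta$ be the stabilizer of $\theta$. The value at $1$ of the Euler--Poincar\'e function of $\sigma$ is the formal degree \cite[\S III.4]{SS97}, \cite{Vig90}. Thus
\begin{equation}\label{eq:EP}
d(\sigma)=\sum_\theta(-1)^{\dim\theta}\,\frac{\dim V_\theta}{\vol(G_\theta/A(k))},
\end{equation}
where $V_\theta$ is the space of vectors of $\sigma$ fixed by a sufficiently small open normal subgroup of $G_\theta$.

The group $K_1$ fixes a neighbourhood of $x_0$, as one sees over the splitting field. So it fixes the alcove and lies in each $G_\theta$. The walls in each root direction are permuted by the translations $\nu(\varpi_i)$, $\nu\in X_*(T_\Sc)^\Gamma$. So the diameter of the alcove is bounded. Hence $\lambda(G_\theta)$ lies in a fixed finite set modulo $\lambda(A(k))$. By Proposition \ref{prop:hecke}, the indices $[G_\theta:K_1A(k)]$ are at most a constant $b$.

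By \eqref{eq:EP}, the positive number $b!\,\vol(K_1A(k)/A(k))\,d(\sigma)$ is an integral linear combination of the $\dim V_\theta$. It is at most a constant $D$. The irreducible representations of the pro-$p$ group $K_1$ have $p$-power dimension. If all those in $\sigma$ had dimension greater than $D$, this positive integer would be divisible by a power of $p$ greater than $D$. This proves (a).

(b) \emph{There is a constant $n$ such that $\sigma$ has a non-zero vector fixed by the congruence subgroup $K_n^\Sc$ of $G_\Sc(k)$.}

An irreducible representation of a finite $p$-group of dimension $p^j>1$ is induced from a normal subgroup of index $p$. So its restriction to the derived group has constituents of dimension at most $p^{j-1}$. By induction it is trivial on the $(j+1)$-st derived group. Now (b) follows from (a) and a bounded number of applications of Lemma \ref{lem:comm}.

(c) \emph{There is a constant $n'\geq n$ such that every element of $K_{n'}$ in the image of $T_\Sc(k)$ is in the image of $T_\Sc(k)\cap K_n^\Sc$.}

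By Lemma \ref{lem:over}, it suffices to treat $x\in\bT_\Sc({}^*F)$ whose image lies in $\bG(\fkm)$. The roots span a subgroup of finite index in $X^*(T_\Sc)$, so $x\in\bT_\Sc(R)$. Its reduction is an $F$-point of the kernel of $T_\Sc\to T$, a finite group of multiplicative type. As $F$ has characteristic $p$, this point has order prime to $p$. So it lifts to an $R$-point $z$ of the kernel. Then $xz^{-1}\in\bT_\Sc(\fkm)$ has the same image as $x$. This proves (c).

The image of $K_n^\Sc$ is normal in $K_n$ and contains $K_n\cap U$ and $K_n\cap U^-$. So $K_n$ acts on the space of $K_n^\Sc$-fixed vectors through a quotient of the abelian group $K_n\cap T$. Let $v$ be an eigenvector, with eigencharacter $\chi_0$. By (c), the restriction of $\chi_0^{-1}$ to $K_{n'}\cap T$ extends to a character of $T(k)$ that is trivial on the image of $T_\Sc(k)$. Its parameter dies in $H^1(W_k,\hat T/Z(\hat G))$, so it comes from $H^1(W_k,Z(\hat G))$. This gives a character $\chi$ of $G(k)$ for which $v$ is $K_{n'}$-fixed in $\sigma\otimes\chi$.
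\end{proof}

\section{Transfer factors over close local fields}\label{sec:factors}

\subsection{A lemma on tori}
Let $\bS$ be a torus over $R$ split by $R_E$. We use $\langle\ ,\ \rangle$ for both the Langlands and the Tate--Nakayama pairings. For results close to the following lemma, see \cite{AV24}.

\begin{lemma}\label{lem:tori}
The following identities hold for almost all $i$.
\begin{enumerate}
\item $\langle a^{(i)},x_i\rangle=1$, if $x\in\bS(\fkm)$ and the classes $a^{(i)}\in H^1(W_{F_i},\hat S)$ are $m$-ramified for a fixed $m$.
\item $\langle a_i,x_i\rangle=\langle a,\bar x\rangle$, if $x\in\bS(R)$ and $a\in H^1(W_F,\hat S)$.
\item $\langle c_i,s\rangle=\langle\bar c,s\rangle$, if $c\in Z^1(\Gamma,\bS(R_E))$ and $s\in\hat S^\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The norm map $\mathrm{Res}_{R_E/R}\bS\to\bS$ is smooth. So $x$ is the norm of some $y\in\bS(R_E)$ with $\bar y=1$. Then $\langle a^{(i)},x_i\rangle$ is the pairing of $y_i$ with $a^{(i)}|_{W_{E_i}}$. By class field theory this restriction defines a character of the split torus $S_i(E_i)$ of bounded conductor. So it is trivial on $y_i$.

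(2) Let $W_{E/F}$ be the relative Weil group, an extension of $\Gamma$ by $E^\times$. The transfer in homology is an isomorphism $H_1(W_{E/F},X_*(S))\to S(F)$, and the Langlands pairing is the evaluation of cocycles on cycles \cite{Lan97}. Represent $\bar x$ by a finite cycle $\sum_w\nu_w\otimes w$. Lift each $w$ to $W_F$ and choose a corresponding $w_i\in W_{F_i}$. The cycle condition involves only the images in $\Gamma$. So $\sum\nu_w\otimes w_i$ is a cycle. It defines $x_i'\in S_i(F_i)$ with $\langle a_i,x_i'\rangle=\langle a,\bar x\rangle$.

The formula for the transfer expresses $x_i'$ as a finite product of values of cocharacters. Their arguments are the images in $E_i^\times$ of words in the $w_i$ and in coset representatives for $W_{E_i}$, which we choose compatibly. By \eqref{eq:cft}, $x'$ lies in $\bS(R)$ and has reduction $\bar x$. Now apply (1) to $x'x^{-1}$.

(3) Corresponding sections of $W_F\to\Gamma$ and $W_{F_i}\to\Gamma$ give $2$-cocycles representing the fundamental classes. By \eqref{eq:cft} they are the reduction and the components of some $u\in Z^2(\Gamma,R_E^\times)$. The cocycle $\bar c$ is cohomologous to $\nu\cup\bar u$ for some $\nu\in X_*(S)$ of norm zero. The quotient of $c$ by $\nu\cup u$ defines an $\bS$-torsor with an $F$-point, hence with an $R$-point. So $c_i$ is cohomologous to $\nu\cup u_i$ for almost all $i$. Both pairings equal $\nu(s)$.
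\end{proof}

\subsection{On the transfer factors}
Fix $(\varphi,s,H_1,\xi_1)$ over $F$. These data are inflated from $W_F/I_F^m$ for some $m$. So they define data of the same kind over $F_i$, with transfer factors $\Delta_i$.

\begin{proposition}\label{prop:factors}
Every strongly regular element of $G(F)$ has a lift $\delta\in\bG(R)$ with the following properties.
\begin{enumerate}
\item There is a finite set $\Sigma\subset\bH_1(R)$ whose reductions represent the stable classes in $H(F)$ related to $\bar\delta$. For almost all $i$, its components represent the stable classes in $H_i(F_i)$ related to $\delta_i$.
\item For $\gamma\in\Sigma$ and almost all $i$, we have $\Delta_i(\gamma_i,\delta_i)=\Delta(\bar\gamma,\bar\delta)$, and likewise for $D_G$ and $D_H$.
\item Each stable conjugate of $\bar\delta$ has a lift $\delta'$ such that $\delta_i'$ is stably conjugate to $\delta_i$ for almost all $i$.
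\end{enumerate}
\end{proposition}

\begin{proof}
The scheme of maximal tori of $\bG$ is smooth. So the centralizer $S$ of the given element lifts to a maximal torus $\bS$, and the element lifts to some $\delta\in\bS(R)$. Enlarge $E$ so that it splits $S$ and $H_1$. By Hensel's lemma there is $h\in\bG_\Sc(R_E)$ conjugating $\bT$ to $\bS$. The elements $\alpha(\delta)-1$ are units of $R_E$, and $\delta_i$ is strongly regular for almost all $i$.

Let $T_H$ be the torus of the pinning of $H$. Consider the finite $\Gamma$-set of admissible isomorphisms $S\to T_H$ over $E$, modulo the Weyl group of $H$. It is the same for $F$ and for $F_i$. Since $H$ is quasi-split, each fixed point is realized by an $F$-embedding $j:S\to H$ \cite[8.6]{BS68}, \cite{Rag04}. The elements $j(\bar\delta)$, one for each fixed point, represent the stable classes related to $\bar\delta$. The same description holds over $F_i$.

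The embeddings in a given class form a smooth $R$-scheme, a twist of $\bH/\bT_H$. So $j$ lifts to $R$. The point $j(\delta)$ lifts to $\gamma\in\bH_1(R)$, because the kernel of $\bH_1\to\bH$ is an induced torus. This proves (1). Lifting embeddings $S\to G$ in the same way proves (3).

For (2), the assertion about $D_G$ and $D_H$ holds because the $\alpha(\delta)-1$ are units. We compute the transfer factors with the admissible embedding that takes $j(\delta)$ to $\delta$, so the terms $\Delta_{III_1}$ are $1$. Choose $a$-data $a_\alpha\in R_E^\times$, which exist by Hilbert's Theorem 90, and use their reductions and their components. Choose $\chi$-data $\chi_\alpha$ over $F$. Viewed as characters of Weil groups, they transfer to $\chi$-data over $F_i$. There are four terms to compare.
\begin{itemize}
\item The term $\Delta_I$ is the pairing of $s$ with the splitting invariant \cite[\S 2.3]{LS87}. That cocycle is a product of $h$, its Galois conjugates, the elements $\alpha^\vee(a_\alpha)$ and Tits representatives. So it has values in $\bS_\Sc(R_E)$, and Lemma \ref{lem:tori}(3) applies.
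\item The term $\Delta_{II}$ is a product of values $\chi_\alpha((\alpha(\delta)-1)/a_\alpha)$. The arguments are units, so Lemma \ref{lem:tori}(2) applies.
\item The term $\Delta_{III_2}$ is the pairing of $\gamma$ with a class in $H^1(W_F,\hat S_1)$, where $S_1$ is the preimage of $j(S)$ in $H_1$ \cite[\S\S 3.5, 4.4]{LS87}. This class is built from $\xi_1$ and the $L$-embeddings of \cite[\S\S 2.5--2.6]{LS87}. Their formulas involve only the $\chi_\alpha$, coset representatives in $W_F$ and data in the dual groups. So the class over $F_i$ is the transfer of the class over $F$, and Lemma \ref{lem:tori}(2) applies.
\item The Whittaker normalization is the local constant of the virtual representation $X^*(T)_\BC-X^*(T_H)_\BC$. It is preserved by \cite[Proposition 3.7.1]{Del84}.\qedhere
\end{itemize}
\end{proof}

Propositions \ref{prop:char}, \ref{prop:generic}, \ref{prop:degree} and \ref{prop:factors} together give Theorem \ref{thm:intro}.

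\section{The local Langlands conjecture over $F$}\label{sec:main}

\subsection{Some lemmata on parameters}

\begin{lemma}\label{lem:param}
Let $G$ be quasi-split over a non-archimedean local field $k$.
\begin{enumerate}
\item A tempered parameter $\varphi$ is determined by $\varphi^\sms$.
\item Fix an open subgroup $P'$ of wild inertia, normal in $W_k$ and acting trivially on $\hat G$. There are finitely many classes of discrete parameters that are trivial on $P'$ and have a given composite with ${}^LG\to\hat A$.
\item If $\varphi$ is discrete, tempered and $m$-ramified, then the right side of the formula in (L2) is bounded in terms of $m$, $q$ and $\dim G$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard.

(1) Polar decomposition recovers from $\varphi^\sms$ both $\varphi|_{W_k}$ and the restriction of $\varphi$ to the diagonal torus of $\SL_2$. The latter determines $\varphi|_{\SL_2}$ up to conjugation in the reductive group $Z_{\hat G}(\varphi(W_k))$.

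(2) There are finitely many classes of homomorphisms $\SL_2\to\hat G$. Fix one, with centralizer $C$ in $\hat G^\natural$ and $\mathfrak c=\mathrm{Lie}(C)$. Let $W^0\subset W_k/P'$ be the dense finitely generated subgroup generated by wild inertia, a tame generator and a Frobenius element $\mathrm{Fr}$. Consider the cocycles on $W^0$ that commute with our $\SL_2$ and have the given image in $\hat A$. They form a variety of finite type with an action of $C$.

At a discrete parameter, $W^0$ acts on $\mathfrak c$ through a finite quotient and without invariants. Then $H^1(W^0,\mathfrak c)$ is an extension of a subspace of $(\mathfrak c^{I_k}(-1))^{\mathrm{Fr}}$ by $(\mathfrak c^{I_k})_{\mathrm{Fr}}$, and both vanish. So the $C$-orbit of the parameter is open. There are only finitely many open orbits.

(3) We have $|\gamma(0,\Ad\circ\varphi,\psi)|=q^{a/2}|L(1,\Ad\circ\varphi)/L(0,\Ad\circ\varphi)|$, where the conductor $a$ is at most $(m+1)\dim G$. The Frobenius eigenvalues in the $L$-factor have absolute value at most $1$. So the ratio of $L$-values is at most $(2/(1-q^{-1}))^{\dim G}$. Finally $\dim\rho_\pi\leq|\CS_\varphi|\leq|\CS_\varphi^\natural|$.
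\end{proof}

\subsection{On the Fargues--Scholze parameters}
Li-Huerta works with a cofinal system of pro-$p$ congruence subgroups $J\subset G(F)$, and with subgroups $J_i$ converging to $J$. For large $i$ he constructs isomorphisms $\CH(G(F),J)\cong\CH(G_i(F_i),J_i)$ from bijections of double cosets. They trivialize the sheaf of Hecke algebras on his family of fields \cite[\S 6 and Appendix A]{LH24}. In particular they match the double coset of a convergent sequence with that of its limit. The complex Hecke algebras are finitely generated, so for almost all $i$ these isomorphisms are restrictions of those of Proposition \ref{prop:hecke}. They therefore give the same transfer $\pi\mapsto\pi_i$.

\begin{theorem}[{\cite[Theorems A and B]{LH24}}]\label{thm:LH}
Fix $\ell\neq p$ and a sufficiently small $J$. There is a $d$ such that the following holds for all large $i$. Let $\pi$ be an irreducible representation of $G(F)$ over $\bar\BF_\ell$ or $\bar\BQ_\ell$ with $\pi^J\neq0$, and let $\pi_i$ be its transfer. Then the Fargues--Scholze parameters of $\pi$ and $\pi_i$ are $d$-ramified. They correspond under Deligne's isomorphism in the case of $\bar\BF_\ell$. Their restrictions to wild inertia correspond in the case of $\bar\BQ_\ell$.
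\end{theorem}

We now introduce the following hypothesis on $G$.

\medskip
\noindent(H) \emph{For almost all $i$, every standard Levi subgroup of $G_i$, including $G_i$, has a parametrization satisfying \textup{(L1)} and \textup{(L2)}.}
\medskip

\begin{proposition}\label{prop:FS}
Assume (H) and fix $n$. For almost all $i$, we have $\FS(\pi_i)=\FS(\pi)_i$ for all $\pi\in\Irr_n(G)$.
\end{proposition}

\begin{proof}
For each standard Levi subgroup $M$, the set $\Irr_n(M)$ contains finitely many supercuspidal representations up to unramified twist \cite{Ber84}. By \eqref{eq:level}, Proposition \ref{prop:basic} and the properties of $\FS$, it suffices to treat a single supercuspidal $\pi$. We may assume that $\pi$ is trivial on $A_t$.

Then $\pi_i$ is supercuspidal with central character of finite order. By (H), $\FS(\pi_i)$ is the semisimplification of a discrete parameter. By Theorem \ref{thm:LH} this parameter is $d$-ramified. So it is the transfer of a discrete parameter $\varphi^{(i)}$ for $G$, which agrees with $\FS(\pi)$ on wild inertia. The composite of $\varphi^{(i)}$ with ${}^LG\to\hat A$ corresponds to the central character of $\pi_i$ on $A(F_i)$. So it is independent of $i$. By Lemma \ref{lem:param}(2), the $\varphi^{(i)}$ equal a single $\varphi$ for almost all $i$. It remains to prove that $\varphi^\sms=\FS(\pi)$.

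Let $x\in\BC$ be the difference of corresponding excursion values of $\varphi^\sms$ and $\FS(\pi)$. Take any $\ell\neq p$ and any $\iota:\BC\cong\bar\BQ_\ell$. Choose $J$ with $\pi^J\neq0$, and then an $i$ for which all the preceding statements and Theorem \ref{thm:LH} for this $\ell$ hold.

The supercuspidal representations $\iota\pi$ and $\iota\pi_i$ have central characters of finite order. So they have stable lattices $L$ and $L_i$ \cite[II.4.12]{Vig96}. Then $L^J$ and $L_i^{J_i}$ are lattices in the same module over the integral Hecke algebra. So their reductions have a common composition factor. Taking $J$-invariants is exact, so this factor comes from irreducible subquotients of the reductions of $L$ and $L_i$ that are transfers of each other. By Theorem \ref{thm:LH} and \S\ref{sec:FS}, $\iota(x)$ lies in the maximal ideal of $\bar\BZ_\ell$.

This holds for every $\ell$ and $\iota$. If $x$ were transcendental, some $\iota$ would send it to a unit. If $x$ were algebraic and non-zero, it would be a unit for all but finitely many $\ell$. So $x=0$, and $\varphi^\sms=\FS(\pi)$.
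\end{proof}

\subsection{On the depth of the packets}

\begin{proposition}\label{prop:bound}
Assume (H), and let $\varphi$ be a tempered parameter for $G$. There is an $n$ such that $\Pi_{\varphi_i}\subset\Irr_n(G_i)$ for almost all $i$.
\end{proposition}

\begin{proof}
Let $\varphi$ be $m$-ramified. Choose $\pi^{(i)}$ in the finite set $\Pi_{\varphi_i}$ such that the least $n$ with $\pi^{(i)}\in\Irr_n(G_i)$ is as large as possible. Up to an unramified twist, its supercuspidal support is $(M_i,\sigma^{(i)})$ with $\sigma^{(i)}$ unitary. The Levi subgroup $M$ is the same for almost all $i$.

By (L1) and compatibility with parabolic induction, $\FS(\sigma^{(i)})$ is $m$-ramified. Hence so is the discrete parameter of $\sigma^{(i)}$. By (L2) and Lemma \ref{lem:param}(3), the formal degrees $d(\sigma^{(i)})$ are bounded. Proposition \ref{prop:degree} gives $n'$ and characters $\chi^{(i)}$ with $\sigma^{(i)}\otimes\chi^{(i)}\in\Irr_{n'}(M_i)$.

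By Theorem \ref{thm:LH}, $\FS(\sigma^{(i)}\otimes\chi^{(i)})$ is $d$-ramified for a fixed $d\geq m$. It is the twist of $\FS(\sigma^{(i)})$ by the parameter of $\chi^{(i)}$. So that parameter is $d$-ramified as well. By Lemma \ref{lem:tori}(1), the characters $\chi^{(i)}$ are trivial on $\bT(\fkm)$. They are also trivial on the unipotent radicals of the two opposite Borel subgroups of $M_i$, hence on $\mathbf M(\fkm)$. By Lemma \ref{lem:over}, they are trivial on $K_{n,i}\cap M_i$ for a fixed $n\geq n'$. So $\sigma^{(i)}\in\Irr_n(M_i)$, and \eqref{eq:level} gives $\pi^{(i)}\in\Irr_n(G_i)$.
\end{proof}

\subsection{The construction}
The following theorem contains Theorem \ref{thm:main}: take for the $F_i$ the fields given there.

\begin{theorem}\label{thm:precise}
Let $G$ be a quasi-split group over $F$ satisfying (H).
\begin{enumerate}
\item $G$ has a parametrization satisfying (L1) and (L2). For each tempered $\varphi$ and almost all $i$, the map $\pi\mapsto\pi_i$ is a bijection $\Pi_\varphi\to\Pi_{\varphi_i}$, and $\rho_{\pi_i}=\rho_\pi$.
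\item If (L3) holds for almost all $G_i$, then it holds for $G$.
\item If (L4) holds for almost all $G_i$, and the groups $H_1$ also satisfy (H), then (L4) holds for $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) For a tempered parameter $\varphi$, define
\[
\Pi_\varphi=\{\pi\text{ irreducible and tempered}\mid\FS(\pi)=\varphi^\sms\}.
\]
By Lemma \ref{lem:param}(1), these sets are disjoint. By the same lemma and (L1), the packets over $F_i$ are given by the same formula.

Let $\pi$ be tempered. For almost all $i$, $\pi_i$ is tempered and $\FS(\pi_i)=\FS(\pi)_i$, by Propositions \ref{prop:basic} and \ref{prop:FS}. For one such large $i$, the tempered parameter of $\pi_i$ is the transfer of a tempered parameter $\varphi$ for $G$, and $\varphi^\sms=\FS(\pi)$. So the sets $\Pi_\varphi$ partition the tempered dual, and (L1) holds.

Now fix $\varphi$, and let $n$ be any integer at least as large as that of Proposition \ref{prop:bound}. For almost all $i$, the bijection $\Irr_n(G)\to\Irr_n(G_i)$ preserves temperedness and $\FS$. So it maps $\Pi_\varphi\cap\Irr_n(G)$ onto $\Pi_{\varphi_i}$. The latter set has $|\Irr(\CS_\varphi)|$ elements, since $S_{\varphi_i}=S_\varphi$. This number does not depend on $n$. Hence $\Pi_\varphi\subset\Irr_n(G)$, and $\Pi_\varphi\to\Pi_{\varphi_i}$ is a bijection for almost all $i$.

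There are finitely many bijections $\Pi_\varphi\to\Irr(\CS_\varphi)$. So the bijection $\pi\mapsto\rho_{\pi_i}$ is the same for almost all $i$, and we take it as the definition of $\rho_\pi$. Discreteness of $\varphi$, the group $\CS_\varphi^\natural$, and the conductor and $L$-factor of $\Ad\circ\varphi$ are preserved by Deligne's isomorphism. So (L2) follows from Proposition \ref{prop:basic}(1).

(2) This follows from Proposition \ref{prop:generic}.

(3) Take a strongly regular element of $G(F)$, and choose $\delta$ and $\Sigma$ as in Proposition \ref{prop:factors}. By (1) and Proposition \ref{prop:char}, for almost all $i$ we have
\[
\sum_{\pi\in\Pi_\varphi}\tr\rho_\pi(s)\,\Theta_\pi(\bar\delta)=\sum_{\pi'\in\Pi_{\varphi_i}}\tr\rho_{\pi'}(s)\,\Theta_{\pi'}(\delta_i).
\]
Taking $s=1$ and using Proposition \ref{prop:factors}(3), we see that $S\Theta_\varphi$ is stable. The same argument for $H_1$ gives $S\Theta_{\varphi^1}(\bar\gamma)=S\Theta_{\varphi^1_i}(\gamma_i)$ for each $\gamma\in\Sigma$ and almost all $i$. By Proposition \ref{prop:factors}(1) and (2), for almost all $i$ the two sides of the identity in (L4) at $\bar\delta$ equal the two sides of the identity over $F_i$ at $\delta_i$. The latter identity holds by assumption.
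\end{proof}

\subsection{Some remarks on the scope of the result}

\subsubsection{Compatibility with close fields}
The packets $\Pi_\varphi$ are defined without reference to the ultrafilter, and so is Li-Huerta's transfer. A statement that holds almost everywhere for every non-principal ultrafilter holds for all large $i$. So if the assumption in (H) holds for all large $i$, then the transfer maps $\Pi_\varphi$ onto $\Pi_{\varphi_i}$ for all large $i$. The compatibility of the correspondence with close fields, which is assumed in \cite{AK26}, is thus a consequence of the conjecture in characteristic $0$.

\subsubsection{What is not proved}
Theorem \ref{thm:main} is a reduction; we do not prove Conjecture \ref{conj} over $p$-adic fields. The character identities over $F$ are obtained as identities of functions on the strongly regular set. We do not prove that characters are locally integrable or that matching test functions exist in characteristic $p$. Groups that are not quasi-split are not treated, since Theorem \ref{thm:LH} is stated for quasi-split groups.

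\end{document}
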